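\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}_n}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title{The exact fractal dimension of the eigenvectors in the Moshe--Neuberger--Shapiro random matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fractal dimension of the eigenvectors of the critical Moshe--Neuberger--Shapiro random matrix model, at every coupling. In its preferred basis this model is a band matrix whose variances decay as the inverse square of the distance. We prove that all but $o(n)$ of its $n$ eigenvectors are carried by $n^{D+o(1)}$ sites, where $D\in(0,1)$ is an explicit ratio of two Fermi integrals depending on the eigenvalue. The same exponent governs the mass at every intermediate length scale, and the squared amplitude at a uniformly chosen site is $n^{D-2+o(1)}$. These statements hold in probability. The proof combines the free fermion structure of the model with an asymptotic independence of length scales. The latter also shows that the corresponding exponents of the critical power-law band matrix on a lattice do not fluctuate.
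\end{abstract}

\section{Introduction}

This paper concerns the eigenvectors of the random matrix model of Moshe, Neuberger and Shapiro \cite{MNS}, called the MNS model below. The model couples a Hermitian matrix $H$ to a unitary matrix $U$, whose eigenbasis serves as a preferred basis. The eigenvalues of $H$ are distributed as trapped free fermions at positive temperature. Their local statistics were derived rigorously by Johansson \cite{Johansson} for the grand canonical ensemble, and by Liechty and Wang \cite{LW} at fixed dimension. In the critical regime the bulk statistics lie between those of the sine process and the Poisson process.

Much less is known about the eigenvectors. Kravtsov and Muttalib \cite{KM} argued that they are multifractal, by comparing the model with the critical power-law band matrix of \cite{MFDQS}, a standard model of the Anderson transition. The physical literature gives the exponents of such ensembles through expansions at small and large bandwidth \cite{Levitov,ME}, and numerically in between; see the review \cite{EMreview}. Bogomolny and Giraud \cite{BG} conjectured a relation between the mean eigenvector entropy and the eigenvalue number variance. Rigorous results exist for other models. Von Soosten and Warzel \cite{vSW} proved non-ergodic delocalization in the Rosenzweig--Porter model, Keating and Uebersch\"ar \cite{KU} proved multifractal scaling for point-like potentials, and Fan, Yang and Yin \cite{FYY} studied localization lengths of power-law band matrices.

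We compute, at all couplings, the two exponents of the MNS model that describe typical behavior: the amplitude of an eigenvector on the sites that carry its mass, and its amplitude at a generic site. We know of no earlier rigorous computation of these exponents for a critical band matrix. An average cannot settle the question, because a mixture of localized and fully extended states can have the same mean entropy as a family of fractal states. The main work is therefore a law of large numbers for individual amplitudes.

Our starting point is the idea of \cite{LW}: the ensemble of fixed dimension is extracted, by a contour integral in the fugacity, from a determinantal process whose kernel has Fermi factors as eigenvalues. It is also shown there that the Mehler kernel and a Cauchy kernel have the same Fredholm determinant. These two kernels describe the spectra of $H$ and of $U$. So one randomization of the dimension makes both spectra determinantal. We control spatial correlations with the second process, evaluate a derivative in the fugacity with the first, and return to fixed dimension by the contour integral.

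\subsection{Notation}

We fix $c>0$, let $n\to\infty$, and put $q=e^{-c/n}$. On the circle $\T=\R/n\Z$, we write $|t|$ for the distance to $0$, $B_r=\{|t|\le r\}$, and $\one_r$ for multiplication by the indicator of $B_r$. The symbol $\|\cdot\|$ denotes the Euclidean or operator norm, $\|\cdot\|_1$ the trace norm and $\|\cdot\|_2$ the Hilbert--Schmidt norm. Constants $C$ may depend on $c$ and on a compact interval $I$ of energies.

An event has \emph{overwhelming probability} if it fails with probability $O(n^{-k})$ for every $k$. For nonnegative random variables we write
\begin{itemize}
\item $X\prec Y$ if, for every $\epsilon>0$, $X\le n^\epsilon Y$ with overwhelming probability;
\item $X\lesssim Y$ if, for every $\epsilon>0$, there is $\delta>0$ with $\Prob(X>n^\epsilon Y)\le n^{-\delta}$ for large $n$.
\end{itemize}
Both are meant uniformly in the deterministic data. Thus polynomially many bounds of the first kind, or $O(\log n)$ bounds of the second kind, may be used at once.

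\subsection{Definition of the model}

Let $\Prob_N$ be the probability measure on pairs of an $N\times N$ Hermitian matrix $H$ and a unitary matrix $U$ that is proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\frac{n}{2(1-q^2)}\Tr(H-qUHU^*)^2\Big)\,dH\,dU,
\end{equation}
where $dH$ is Lebesgue measure and $dU$ is Haar measure. The trace equals $(1-q)^2\Tr H^2+q\Tr[U,H][U,H]^*$, so this is the weight of \cite{MNS} up to a scaling of $H$. The \emph{critical MNS model} is $\Prob_n$. Other dimensions $N$ occur only in the proof.

Write the eigenvalues of $U$ as $e^{2\pi it/n}$, $t\in\Xi\subset\T$. We call the elements of $\Xi$ \emph{sites}, and express all vectors and matrices in the eigenbasis of $U$, indexed by the sites. Let $\varphi_k$ be the orthonormal Hermite functions for the weight $e^{-x^2/2}$, and put
\begin{equation}\label{eq:kernels}
M_H(x,y)=\sum_{k\ge0}q^k\varphi_k(x)\varphi_k(y),\qquad M_U(s,t)=\frac1n\sum_{k\ge0}q^ke^{2\pi ik(s-t)/n}.
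\end{equation}
The following facts are known \cite{MNS,BK,LW}, and the gas in part (b) goes back to Gaudin \cite{Gaudin}. We check our normalization in Appendix \ref{app}.

\begin{prop}\label{prop:model}
Under $\Prob_N$:
\begin{enumerate}[label=(\alph*)]
\item The eigenvalues of $\sqrt n\,H$ have density proportional to $\det[M_H(x_j,x_k)]_{j,k=1}^N$.
\item The sites have density proportional to $\det[M_U(t_j,t_k)]_{j,k=1}^N$.
\item Given $\Xi$, the entries $H_{st}$ are centered Gaussians, independent up to Hermitian symmetry and circular off the diagonal, with
\[
\E\big[|H_{st}|^2\mid\Xi\big]=\sigma(s-t),\qquad \sigma(t)=\frac{1-q^2}{n\,|1-qe^{2\pi it/n}|^2}.
\]
\end{enumerate}
\end{prop}

We have $\sigma(t)\to2c/(c^2+4\pi^2t^2)$, which is the critical power-law profile with bandwidth $b=c/2\pi$. Uniformly in $n$,
\begin{equation}\label{eq:sigma}
C^{-1}(1+|t|)^{-2}\le\sigma(t)\le C(1+|t|)^{-2}.
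\end{equation}

\subsection{Statement of results}

Let $\lambda_1<\lambda_2<\dotsb$ be the eigenvalues of $H$ and $\psi_1,\psi_2,\dotsc$ its unit eigenvectors. The mass of $\psi_i$ near a site $t$ is
\[
m_i(t,r)=\sum_{s\in\Xi,\ |s-t|\le r}|\psi_i(s)|^2 .
\]
Define
\begin{equation}\label{eq:D}
p(E,y)=\frac{e^c-1}{e^c-1+e^{c(E^2/4+y^2)}},\qquad D(E)=\frac{\int_\R p(E,y)^2\,dy}{\int_\R p(E,y)\,dy}\in(0,1).
\end{equation}
In terms of polylogarithms, $D(E)=1-\Li_{-1/2}(-a)/\Li_{1/2}(-a)$ with $a=(e^c-1)e^{-cE^2/4}$.

\begin{thm}\label{thm:main}
Let $c>0$, let $(H,U)$ have law $\Prob_n$, and choose $i$ uniformly from $\{1,\dotsc,n\}$. The following limits hold in probability as $n\to\infty$.
\begin{enumerate}[label=(\alph*)]
\item If the site $t$ is chosen with probability $|\psi_i(t)|^2$, then
\[
\frac{\log|\psi_i(t)|^2}{\log n}+D(\lambda_i)\to0 .
\]
\item With the same choice of $t$, for every $\alpha\in(0,1)$,
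\[
\frac{\log m_i(t,n^\alpha)}{\log n}+(1-\alpha)D(\lambda_i)\to0 .
\]
\item If $t$ is chosen uniformly from $\Xi$, independently of $i$, then
\[
\frac{\log|\psi_i(t)|^2}{\log n}+2-D(\lambda_i)\to0 .
\]
\end{enumerate}
\end{thm}

\begin{rmk}
\begin{enumerate}[label=(\roman*)]
\item Fix $\delta\in(0,1)$. By (a) and Markov's inequality, with probability tending to one the following holds for all but $o(n)$ indices $i$: the smallest set of sites carrying mass $\delta$ of $\psi_i$ has $n^{D(\lambda_i)+o(1)}$ elements.
\item With $b=c/2\pi$ we have $D(0)\sim\sqrt2\,\pi b$ as $b\to0$, and $1-D(0)\sim1/(4\pi b)$ as $b\to\infty$. These are the perturbative predictions for the power-law band matrix \cite{ME,BG}.
\item By \cite[Theorem 3(b)]{LW}, the local eigenvalue process at $E$ is determinantal, with Fourier symbol $p(E,\cdot)$ up to scaling. Its level compressibility is $\int p(1-p)\,dy/\int p\,dy=1-D(E)$, in agreement with the conjecture of \cite{BG}. The exponents in (a) and (c) add up to $2$, as the symmetry proposed in \cite{MFME} requires.
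\item Moments such as $\sum_t|\psi_i(t)|^4$ can be dominated by rare sites. We do not compute their exponents.
\end{enumerate}
\end{rmk}

\subsection{A related model}

The law of large numbers behind Theorem \ref{thm:main} does not need exact solvability. Evers and Mirlin \cite{EMfluct} concluded from simulations that the fractal dimensions of the critical power-law band matrix do not fluctuate. We prove this for the exponents considered above.

\begin{thm}\label{thm:lattice}
Let $\Xi=\Z/n\Z$, and let $H$ be Gaussian as in Proposition \ref{prop:model}(c), with any even profile $\sigma$ satisfying \eqref{eq:sigma}. There are deterministic functions $d_n(\alpha,E)$ such that the conclusions of Theorem \ref{thm:main} hold with $D$ replaced by $d_n(1,\cdot)$ in (a) and (c), and with $(1-\alpha)D$ replaced by $d_n(1,\cdot)-d_n(\alpha,\cdot)$ in (b).
\end{thm}

For the lattice model we do not prove that $d_n$ converges.

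\subsection*{Outline}

Section \ref{sec:gc} treats the grand canonical ensemble and the return to fixed dimension. Section \ref{sec:resolvent} contains the resolvent estimates. Theorems \ref{thm:main} and \ref{thm:lattice} are proved in Sections \ref{sec:main} and \ref{sec:lattice}, and Proposition \ref{prop:model} in Appendix \ref{app}.

\section{The grand canonical ensemble of the pair $(H,U)$}\label{sec:gc}

We use three facts about determinantal processes whose kernels are trace class positive contractions.
\begin{enumerate}[label=(D\arabic*)]
\item The number of points in a set is a sum of independent Bernoulli variables, whose means are the eigenvalues of the restricted kernel \cite{HKPV}.
\item Given a point at $t$, the other points are determinantal with kernel $K-K(\cdot,t)K(t,\cdot)/K(t,t)$ \cite{ST}.
\item If $K_1\le K_2$, the processes can be coupled so that the first is contained in the second \cite{Goldman,Lyons}. Hence their total variation distance is at most $\Tr(K_2-K_1)$.
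\end{enumerate}

\subsection{Two determinantal processes}

Both operators in \eqref{eq:kernels} have nonzero eigenvalues $1,q,q^2,\dotsc$. So both determinants in Proposition \ref{prop:model} integrate to $N!\,Z_N$, where
\[
\sum_{N\ge0}Z_Nz^N=\prod_{k\ge0}(1+zq^k),\qquad Z_N=\frac{q^{N(N-1)/2}}{(1-q)\dotsm(1-q^N)} .
\]
Let $\Prob$ be the mixture of the measures $\Prob_N$ with weights proportional to $Z_Nz^N$. Under $\Prob$ each of the two spectra has Janossy densities $\det[zM]/\det(1+zM)$, with $M=M_H$ or $M_U$. As in \cite[Lemma 1]{LW}, each is then determinantal with kernel $zM(1+zM)^{-1}$, whose eigenvalues are $p_k=zq^k/(1+zq^k)$.

We take $z=e^c-1$. Then $\bar N:=\E N=\sum p_k=n+O(1)$, and $N$ has variance of order $n$. The local limit theorem for Bernoulli sums gives
\begin{equation}\label{eq:llt}
\Prob(N=n)\ge C^{-1}n^{-1/2}.
\end{equation}

Put $\varrho_{n,j}(E)=\bar N^{-1}\sqrt n\sum_kp_k^j\varphi_k(\sqrt nE)^2$. For bounded $f$,
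\begin{equation}\label{eq:response}
\E\Tr f(H)=\bar N\int f\varrho_{n,1},\qquad \Cov(\Tr f(H),N)=\bar N\int f(\varrho_{n,1}-\varrho_{n,2}).
\end{equation}
The first formula holds for all $z>0$, and the second follows by applying $z\partial_z$ to it. Moreover,
\begin{equation}\label{eq:density}
\varrho_{n,j}\to\varrho_j:=\frac1{2\pi}\int_\R p(\cdot,y)^j\,dy\quad\text{in }L^1(\R),\qquad j=1,2.
\end{equation}
To see this, first replace $p_k^j$ by $q^{lk}$ and $p^j$ by $e^{-lc(E^2/4+y^2)}$, with $l\ge1$. The claim then follows from Mehler's formula
\[
\sum_kq^{lk}\varphi_k(x)^2=\frac{1}{\sqrt{2\pi(1-q^{2l})}}\exp\Big(-\frac{1-q^l}{1+q^l}\,\frac{x^2}2\Big).
\]
In general $p_k^j=q^kh(q^k)$ with $h$ continuous on $[0,1]$. Replacing $h$ by a polynomial within uniform distance $\epsilon$ changes both sides of \eqref{eq:density} by $O(\epsilon)$ in $L^1$.

\subsection{Correlations of the sites}

The kernel of $\Xi$ is $K(s-t)$, where $K(t)=n^{-1}\sum_kp_ke^{2\pi ikt/n}$. Extend the sequences $p_k$ and $kp_k/n$ by zero to $k<0$. The first has bounded variation, and the second differences of the second have $\ell^1$ norm $O(1/n)$. Summation by parts gives
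\begin{equation}\label{eq:K}
|K(t)|\le C(1+|t|)^{-1},\qquad|K'(t)|\le C(1+|t|)^{-2}.
\end{equation}

The model is invariant under rotations of $\T$. Let $\Prob^0$ be its Palm measure, that is, its law given a site at $0$. The expectation of a sum over sites is $\bar N$ times the $\Prob^0$-expectation of the term at $0$. Define $\Prob_n^0$ from $\Prob_n$ in the same way. Then $\Prob_n^0=\Prob^0(\cdot\mid N=n)$ and $\Prob^0(N=n)=n\Prob(N=n)/\bar N$. Under $\Prob^0$ the remaining sites have kernel
\[
K^0(s,t)=K(s-t)-K(s)K(-t)/K(0),\qquad |K^0(s,t)|\le C(1+|s-t|)^{-1}.
\]

Call a configuration \emph{sparse} if every arc of length one contains at most $\log^3n$ sites. By (D1), Chernoff's bound and \eqref{eq:llt}, even the bound $\log^2n$ holds with overwhelming probability under $\Prob^0$ and $\Prob^0_n$. So the union of two such configurations is also sparse.

\begin{lem}\label{lem:sites}
Let $r\ge1$, and let $F$ be a function of $\Xi\cap B_r$ with $|F|\le1$. Under $\Prob^0$:
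\begin{enumerate}[label=(\alph*)]
\item If $R\ge2r$ and $F'$ is a function of $\Xi\setminus B_R$ with $|F'|\le1$, then $|\Cov^0(F,F')|\le C\sqrt{r/R}$.
\item For every bounded real function $\Psi$ on $\T$,
\[
\Big|\Cov^0\Big(F,\sum_{t\in\Xi}\Psi(t)\Big)\Big|\le C\|\Psi\|_{L^2(B_{2r})}+Cr\int_{|t|>2r}\frac{|\Psi(t)|}{|t|^2}\,dt .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) For $|s|\le r$ and $|t|>R$, the formula $K(s-t)=K(-t)+\int_0^sK'(s'-t)\,ds'$ is a superposition of rank one kernels. With \eqref{eq:K} it gives $\|\one_rK^0(1-\one_R)\|_1\le C\sqrt{r/R}$.

Let $K_1$ be the restriction of $K^0$ to $B_r\cup B_R^c$, and let $K_2$ be its block diagonal part. Under $K_2$ the two regions are independent and have unchanged marginals. We may assume that $r/R$ is small. Since $\|K_1\|\le1-e^{-c}$, the kernel $K_1+(K_2-K_1)_+$ is then a contraction, and it dominates both $K_1$ and $K_2$. By (D3) the two processes are within $\|K_2-K_1\|_1$ in total variation.

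(b) The sum over $B_{2r}$ has variance at most $\int_{B_{2r}}\Psi(t)^2K^0(t,t)\,dt$, which gives the first term. The rest contributes
\[
\int_{|t|>2r}\Psi(t)K^0(t,t)\big(\E^{0,t}F-\E^0F\big)\,dt,
\]
where $\E^{0,t}$ is conditioned on a further site at $t$. By (D2) and (D3), applied on $B_r$,
\[
K^0(t,t)\,|\E^{0,t}F-\E^0F|\le2\int_{B_r}|K^0(s,t)|^2ds\le Cr|t|^{-2}.\qedhere
\]
\end{proof}

\subsection{Return to fixed dimension}

\begin{lem}\label{lem:canonical}
Fix $\alpha<1$ and let $r=n^\alpha$. Uniformly over events $\mathcal A$ determined by the sites in $B_r$ and the entries of $H$ between them,
\[
\Prob^0_n(\mathcal A)\le C\,\Prob^0(\mathcal A)+o(1).
\]
\end{lem}

\begin{proof}
Condition on $S=\Xi\cap B_r$, which we may assume sparse. Then $\mathcal A$ and $N$ are independent. Put $L=zM_U$. The sites outside $B_r$ have Janossy densities proportional to $\det[L']$, where $L'$ is the restriction to $B_r^c$ of the Schur complement
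\[
L-L(\cdot,S)L(S,S)^{-1}L(S,\cdot).
\]
The subtracted operator has rank $|S|$ and lies between $0$ and $L$. Hence $0\le L'\le z$ and
\[
\Tr L'\ge\frac{z(1-2r/n)}{1-q}-z|S|\ge n/C .
\]
Extracting a coefficient by a contour integral,
\[
\Prob^0(N=n\mid S)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\det(1+e^{i\theta}L')}{\det(1+L')}\,e^{-i(n-|S|)\theta}\,d\theta .
\]
For an eigenvalue $\mu$ of $L'$ we have $|1+e^{i\theta}\mu|^2=(1+\mu)^2-2\mu(1-\cos\theta)$. So the integrand has modulus at most $e^{-n\theta^2/C}$, and $\Prob^0(N=n\mid S)\le Cn^{-1/2}$. Now divide by $\Prob^0(N=n)$ and use \eqref{eq:llt}.
\end{proof}

\section{Preliminary estimates of the resolvent}\label{sec:resolvent}

In this section the sites are deterministic, and we use only the bounds \eqref{eq:sigma} on $\sigma$. Distinct sites may have the same position. Fix a sparse configuration $\hat\Xi$, and let $\hat H$ be the Gaussian matrix on $\hat\Xi$ with profile $\sigma$.

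For $\Xi,\tilde\Xi\subset\hat\Xi$, let $G$ and $\tilde G$ be the resolvents of the corresponding principal submatrices at $\zeta=E+i\eta$, extended by zero to $\hat\Xi$. Here $E\in I$ and $\eta\ge0$; at $\eta=0$ the resolvents exist almost surely. Each of $\Xi,\tilde\Xi$ has a distinguished site at the origin, denoted by $0$. Put $u=Ge_0$ and $\tilde u=\tilde Ge_0$. Write $G^r$ and $u^r$ for the same objects built from $\Xi\cap B_r$.

\begin{prop}\label{prop:local}
Let $\eta=0$, fix $\alpha\in(0,1]$, and let $R\ge r=n^\alpha$.
\begin{enumerate}[label=(\alph*)]
\item $1\lesssim|G_{00}|\lesssim1$ and $\|\one_ru\|\lesssim\sqrt r$.
\item $\|u^r\|\lesssim\|\one_ru\|\lesssim\|u^r\|$ and $\|\one_Ru\|\lesssim\sqrt{R/r}\,\|\one_ru\|$.
\item If $\Xi$ and $\tilde\Xi$ coincide outside $B_{r/4}$, then
\[
\frac{\|\one_R\tilde u\|}{\|\one_r\tilde u\|}\lesssim\frac{\|\one_Ru\|}{\|\one_ru\|}.
\]
\item For $t\in\Xi$ with $|t|\ge1$, we have $n^{-1}\|Ge_t\|\,\|u\|\lesssim|G_{t0}|\lesssim|t|^{-1}\|Ge_t\|\,\|u\|$.
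\end{enumerate}
For $\eta\in[n^{-1},1]$, any $\epsilon>0$ and large $n$, we have in addition:
\begin{enumerate}[label=(\alph*),start=5]
\item $\E|G_{00}-G^\ell_{00}|\le n^\epsilon/(\ell\eta)$ for all $1\le\ell\le2n$.
\end{enumerate}
\end{prop}

Part (b) says that the growth of $u$ up to distance $r$ is decided inside $B_r$. Part (c) says that its further growth is decided outside. The rest of the section proves the proposition.

\subsection{Trace norms and small perturbations}

A \emph{weight} is a deterministic diagonal matrix $w\ge0$ with $\Tr w^2\le\log^4n$. Let $G_w$ denote the resolvent with $\zeta$ replaced by $\zeta+iw^2$, so that
\begin{equation}\label{eq:Gw}
G=G_w-iG_ww^2G=G_w-iGw^2G_w .
\end{equation}
The next lemma uses the averaging of Wegner \cite{Wegner} and the moment argument of Combes, Germinet and Klein \cite{CGK}.

\begin{lem}\label{lem:wegner}
Let $H$ be a random Hermitian matrix of dimension at most $n^2$. Suppose its diagonal entries have densities bounded by $C$, and are independent of each other and of the other entries. Then, for every weight $w$,
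\[
\|wG_ww\|\le1,\qquad\|wG_ww\|_1\prec1,\qquad\|wGw\|_1\lesssim1 .
\]
\end{lem}

\begin{proof}
On the support of $w$, the Schur complement formula gives $wGw=T^{-1}$ and $wG_ww=(T-i)^{-1}$. Here $T=\diag(H_{ss}/w_s^2)+T_0$, where $\im T_0\le0$ and $T_0$ is independent of these $H_{ss}$. The first bound follows.

Let $\nu(\delta)$ count the singular values of $T$ that are at most $\delta$. Put $\mathcal R=(T-2i\delta)^{-1}$ and $Y=2\delta\Tr\im\mathcal R$. We have $\im\mathcal R\ge0$ and $\|\mathcal R\|\le1/(2\delta)$. If $x$ is a unit vector with $\|Tx\|\le\delta$, the identity $x=\mathcal RTx-2i\delta\mathcal Rx$ gives $2\delta\im(x^*\mathcal Rx)\ge1/2$. Thus $\nu(\delta)\le2Y$.

The entry $\mathcal R_{ss}$ has the form $(H_{ss}/w_s^2-\omega)^{-1}$ with $\im\omega>0$. So the average of $\im\mathcal R_{ss}$ over $H_{ss}$ is at most $Cw_s^2$. A change of $H_{ss}$ changes $\mathcal R$ by a matrix of rank one, and hence changes $Y$ by at most $2$. Comparing $Y$ with its value at $H_{ss}=0$, we obtain
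\[
\E Y^k=2\delta\sum_s\E\big[\im\mathcal R_{ss}\,Y^{k-1}\big]\le C\delta\,\Tr w^2\;\E(Y+4)^{k-1}.
\]
By induction on $k$, $\nu(\delta)\prec\delta$ for $\delta\ge1$. The case $k=1$ with $\delta=n^{-\epsilon}$ gives $\|T^{-1}\|\lesssim1$. Finally,
\[
\|T^{-1}\|_1\le\nu(1)\|T^{-1}\|+\sum_{1\le2^j\le n^2}2^{-j}\nu(2^{j+1})+1 .
\]
This proves the third bound. The same argument applies to $T-i$, whose inverse has norm at most one, and gives the second.
\end{proof}

Take $w=R^{-1/2}\one_R$. Since $G_w^*w^2G_w\le\im G_w$, averaging over $H_{ss}$ gives $\E\|wG_we_s\|^2\le C$. By \eqref{eq:Gw}, $wG\one_r=(1-iwGw)wG_w\one_r$. Therefore
\begin{equation}\label{eq:apriori}
\|\one_RG\one_r\|_2\lesssim\sqrt{Rr}\qquad\text{for all }r,R\ge1 .
\end{equation}

\begin{lem}\label{lem:perturb}
Let $\Gamma=\sum_j\gamma_jy_j\tilde y_j^*$ be a singular value decomposition, and suppose that $v=x-\Gamma Xv$. Assume that $\|\Gamma\|_1|\tilde y_j^*Xy|\le\theta\|y\|$ for all $j$ and all $y\in\{x,y_1,y_2,\dotsc\}$, where $\theta\le1/4$. Then
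\[
v=x+\sum_jc_jy_j\quad\text{with}\quad\sum_j|c_j|\le2\theta\|x\| .
\]
In particular $\|x\|/2\le\|v\|\le2\|x\|$.
\end{lem}

\begin{proof}
Take $c_j=-\gamma_j\tilde y_j^*Xv$. Then $\sum|c_j|\le\theta(\|x\|+\sum|c_j|)$.
\end{proof}

We apply this when $\hat H=\hat H'+wXw$ with $X$ independent of $\hat H'$. If $G'$ is the resolvent built from $\hat H'$, then $v=wGf$, $x=wG'f$ and $\Gamma=wG'w$ satisfy $v=x-\Gamma Xv$. The same holds for $G_w$, and for rows in place of columns. To check the hypothesis, suppose that the entries of $X$ are centered, jointly Gaussian, orthogonal in $L^2$, and of variance at most $\tau^2$. Then, for vectors $y,y'$ independent of $X$, with overwhelming probability
\begin{equation}\label{eq:gauss}
|y^*Xy'|\le\tau\log n\,\|y\|\,\|y'\| .
\end{equation}

\subsection{Upper bounds}

The next lemma lets us treat a block of small entries as if it were independent of the resolvents.

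\begin{lem}\label{lem:decouple}
Let $w$ be a weight and $0<\kappa\le1$. Let $\mathcal E$ be a symmetric set of pairs of distinct sites on which $\sqrt{\sigma(s-t)}\le C\kappa w_sw_t$. Let $W_{st}=b_{st}\hat H_{st}$, where $b$ is deterministic, supported on $\mathcal E$, and $|b_{st}|\le1$. Then for deterministic vectors $f,g$,
\[
|g^*\tilde GWGf|\prec\kappa\,\|g^*\tilde Gw\|\,\|wGf\| .
\]
\end{lem}

\begin{proof}
We first prove this for $G_w$ and $\tilde G_w$. Let $k=\lceil n^\epsilon\rceil$. Realize the part of $\hat H$ supported on $\mathcal E$ as $\sum_{m=1}^kwX_mw$, with independent and identically distributed Gaussian matrices $X_m$. Their entries have standard deviation at most $\tau=C\kappa k^{-1/2}$. Then $W=\sum_mw(b\circ X_m)w$, where $\circ$ is the entrywise product.

Fix $m$ and let $\hat H'=\hat H-wX_mw$. By Lemma \ref{lem:wegner} and \eqref{eq:gauss}, Lemma \ref{lem:perturb} applies with overwhelming probability. It writes $wG_wf$ as a sum of multiples of vectors independent of $X_m$, and the norms of the summands add up to at most $3\|wG_wf\|$. The same holds for $g^*\tilde G_ww$. Applying \eqref{eq:gauss} to $b\circ X_m$ and each pair of these vectors gives
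\[
|g^*\tilde G_ww(b\circ X_m)wG_wf|\le9\tau\log n\,\|g^*\tilde G_ww\|\,\|wG_wf\| .
\]
Summing over $m$ proves the claim for $G_w$ and $\tilde G_w$, since $k\tau\le C\kappa n^{\epsilon/2}$.

To pass to $G$, write by \eqref{eq:Gw}
\[
Gf=G_wf-i\sum_s(wGf)_s\,G_wwe_s .
\]
Lemma \ref{lem:wegner} gives $\|wG_wf\|\le2\|wGf\|$ and
\[
\sum_s|(wGf)_s|\,\|wG_wwe_s\|\le\|wGf\|\,\|wG_ww\|_2\prec\|wGf\| .
\]
Expand $g^*\tilde G$ in the same way, and apply the first part to each pair of terms.
\end{proof}

For $1\le r\le2n$, let $\phi:\T\to[0,1]$ be $4/r$-Lipschitz, equal to $1$ on $B_{r/4}$ and to $0$ outside $B_{r/2}$. Put $J=[\hat H,\phi]$. Below, $\max_\ell$ runs over $\ell=r,2r,4r,\dotsc$, up to the first value exceeding $n$, and $F$ is a deterministic matrix with at most $n^2$ rows.

\begin{lem}\label{lem:comm}
For $(a,a')=(1,\frac12)$, and also for $(a,a')=(\frac12,1)$,
\[
\|F\tilde GJGf\|\prec\frac1r\ \max_\ell\Big(\frac r\ell\Big)^{a}\|F\tilde G\one_\ell\|_2\ \max_\ell\Big(\frac r\ell\Big)^{a'}\|\one_\ell Gf\| .
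\]
\end{lem}

\begin{proof}
It suffices to treat one row $g^*$ of $F$, because summing over rows costs only a power of $\log n$. Put $v^*=g^*\tilde G$ and $y=Gf$. We split the entries $J_{st}=(\phi(t)-\phi(s))\hat H_{st}$ into groups.

Consider first pairs in $B_r$ with $l\le1+|s-t|<2l$, where $l$ is a power of two. Cover $\T$ by arcs $Q$ of length $O(l)$ with bounded overlap, and assign each such pair to an arc containing it. On these pairs $|\phi(t)-\phi(s)|\le8l/r$. Apply Lemma \ref{lem:decouple} with $\kappa=1$ and with $w$ equal to $l^{-1/2}$ on $Q\cap B_r$ and zero elsewhere. The contribution of $Q$ is $\prec r^{-1}\|v|_{Q\cap B_r}\|\,\|y|_{Q\cap B_r}\|$. By the Cauchy--Schwarz inequality, the sum over $Q$ and $l$ is $\prec r^{-1}\|\one_rv\|\,\|\one_ry\|$.

Every other nonzero entry joins $B_{r/2}$ to $B_\ell\setminus B_{\ell/2}$ for some $\ell=2r,4r,\dotsc$. Here Lemma \ref{lem:decouple} applies with $w=r^{-1/2}\one_r+\ell^{-1/2}\one_\ell$ and $\kappa=\sqrt{r/\ell}$. It bounds this group by
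\[
\frac1r\sqrt{\frac r\ell}\,\Big(\|\one_rv\|+\sqrt{\frac r\ell}\,\|\one_\ell v\|\Big)\Big(\|\one_ry\|+\sqrt{\frac r\ell}\,\|\one_\ell y\|\Big).
\]
The leading factor $\sqrt{r/\ell}$ can be put in either bracket, which gives the two cases.
\end{proof}

\subsection{A lower bound}

\begin{lem}\label{lem:lower}
Let $\eta=0$ and $\ell\ge1$. Then $\ell^{-1}\|FG\one_\ell\|_2\,\|\one_\ell u\|\lesssim\|Fu\|$.
\end{lem}

\begin{proof}
Let $w=\ell^{-1/2}\one_\ell$ and $\tau=n^{-\epsilon}$. By the lower bound in \eqref{eq:sigma}, we can write $\hat H=\hat H'+wXw$ with independent summands, where $X$ is a GUE matrix on $B_\ell$ with entries of variance $\tau^2$. Lemma \ref{lem:wegner} applies to $\hat H'$. Outside an event of polynomially small probability, Lemma \ref{lem:perturb} therefore holds with $\theta=n^{-\epsilon/2}\log n$, both for $wu$ and for the rows of $FGw$.

Put $x=wG'e_0$ and $P=FG'w$. Then $\|wu\|\le2\|x\|$, $\|FGw\|_2\le2\|P\|_2$, and
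\[
Fu=FG'e_0-PXx-\sum_jc_jPXy_j .
\]
Let $s=\tau\|P\|_2\|x\|$. By \eqref{eq:gauss}, the last sum has norm at most $2\theta s\log n$. Given $\hat H'$, the vector $V=FG'e_0-PXx$ is Gaussian, and its real covariance matrix has trace $s^2$. Diagonalizing that matrix gives $\E e^{-\mu\|V\|^2}\le(1+2\mu s^2)^{-1/2}$ for $\mu>0$. Hence $\Prob(\|V\|<\delta s)\le C\delta$. Taking $\delta=n^{-\epsilon/4}$, we conclude that $\|Fu\|\ge n^{-2\epsilon}\|FGw\|_2\|wu\|$ outside an event of polynomially small probability.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

We use the geometric resolvent identity: if a function $\chi$ vanishes on the symmetric difference of $\Xi$ and $\tilde\Xi$, then
\begin{equation}\label{eq:gri}
\chi G-\tilde G\chi=\tilde G[\hat H,\chi]G .
\end{equation}

(a) The upper bounds follow from \eqref{eq:apriori}. Let $H^{(0)}$ be the matrix with the site $0$ removed, and let $\mathbf h$ be the removed column without its diagonal entry. Then
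\begin{equation}\label{eq:schur}
1/G_{00}=H_{00}-\Sigma(E),\qquad\Sigma(E)=E+\mathbf h^*(H^{(0)}-E)^{-1}\mathbf h .
\end{equation}
With $w_t=\sqrt{\sigma(t)}$, the average of $|\Sigma(E)-E|$ over $\mathbf h$ is at most $\|w(H^{(0)}-E)^{-1}w\|_1\lesssim1$. So $1/|G_{00}|\lesssim1$.

(b) By \eqref{eq:gri}, $\phi u^r-u=GJu^r$ and $\phi u-u^r=G^rJu$. Apply Lemma \ref{lem:comm} with $a=1$ to the first identity and with $a=\frac12$ to the second. Together with \eqref{eq:apriori}, this gives
\begin{equation}\label{eq:two}
\|\one_Ru\|\lesssim\sqrt{R/r}\,\|u^r\|,\qquad\|u^r\|\lesssim\max_\ell\frac r\ell\,\|\one_\ell u\| .
\end{equation}
For $\ell>n^\epsilon r$, insert the first bound into the second. We get $\|u^r\|\lesssim\|\one_{n^\epsilon r}u\|+n^{-\epsilon/2}\|u^r\|$, and the last term can be absorbed. Thus $\|\one_Ru\|\lesssim\sqrt{R/r}\,\|\one_{n^\epsilon r}u\|$. Use this with $n^{-\epsilon}r$ in place of $r$, where $\epsilon<\alpha$ is arbitrarily small. It gives $\|\one_Ru\|\lesssim\sqrt{R/r}\,\|\one_ru\|$. The comparison with $\|u^r\|$ now follows from \eqref{eq:two}.

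(c) Taking $\chi=1-\phi$ gives $(1-\phi)\tilde u=-GJ\tilde u$. By Lemma \ref{lem:comm} with $a=1$, and by (b) applied to $\tilde u$,
\[
\|\one_R\tilde u\|\lesssim\|\one_r\tilde u\|\Big(1+\max_\ell\ell^{-1}\|\one_RG\one_\ell\|_2\Big).
\]
By Lemma \ref{lem:lower}, $\ell^{-1}\|\one_RG\one_\ell\|_2\lesssim\|\one_Ru\|/\|\one_\ell u\|\le\|\one_Ru\|/\|\one_ru\|$.

(d) The lower bound is Lemma \ref{lem:lower} with $F=e_t^*$ and $\ell=n$. For the upper bound take the cutoff at scale $|t|$. Then $G_{t0}=-e_t^*GJu$, and Lemma \ref{lem:comm} applies.

(e) With the cutoff at scale $\ell$, we have $|G_{00}-G^\ell_{00}|=|e_0^*G^\ell Ju|\prec\ell^{-1}\|e_0^*G^\ell\|\,\|u\|$. Now $\E\|u\|^2=\eta^{-1}\E\im G_{00}\le C/\eta$, and likewise for $G^\ell$. On the exceptional event use $|G_{00}-G_{00}^\ell|\le2/\eta$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

The following elementary lemma is used twice. The first use removes the randomness, and the second identifies the limit.

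\begin{lem}\label{lem:orth}
For each $n$ let $x_n$ map $[0,1]$ into a real Hilbert space, with $x_n(0)=0$. Suppose that $\limsup_n\|x_n(\beta)-x_n(\alpha)\|\le\beta-\alpha$ for $\alpha<\beta$, and that
\[
\langle x_n(\alpha'),x_n(\beta)-x_n(\alpha)\rangle\to0\qquad\text{for }0<\alpha'<\alpha<\beta\le1 .
\]
Then $\|x_n(\alpha)\|\to0$ for every $\alpha$.
\end{lem}

\begin{proof}
By the first hypothesis, the second extends to $\alpha'=\alpha$. Dividing $[0,\alpha]$ into $k$ equal parts gives $\limsup_n\|x_n(\alpha)\|^2\le\alpha^2/k$.
\end{proof}

\subsection{Reduction to a fixed energy}

Suppose there is a site at $0$. In the notation of \eqref{eq:schur}, put
\[
\xi(E)=\frac{G(E)e_0}{G_{00}(E)}=\big(1,\,-(H^{(0)}-E)^{-1}\mathbf h\big).
\]
The last expression does not involve $H_{00}$. Almost surely the eigenvalues of $H$ are the solutions of $\Sigma(E)=H_{00}$. At an eigenvalue, $\xi(\lambda_i)=\psi_i/\psi_i(0)$ and $\Sigma'(\lambda_i)=|\psi_i(0)|^{-2}$. Let $\gamma$ be the density of $H_{00}$, which is bounded by $C$. A change of variables gives the spectral averaging formula (compare \cite{SW}): if $F\ge0$ does not depend on $H_{00}$, then
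\begin{equation}\label{eq:average}
\E_{H_{00}}\sum_i|\psi_i(0)|^2F(\lambda_i)=\int_\R\gamma(\Sigma(E))F(E)\,dE .
\end{equation}

Put $A(0,E)=0$, and for $\alpha\in(0,1]$ define
\[
A(\alpha,E)=\min\Big\{2,\ \frac{\log\|\one_{n^\alpha}\xi(E)\|^2}{\log n}\Big\},\qquad d_n(\alpha,E)=\E^0A(\alpha,E).
\]
Let $A^{\rm in}(\alpha,E)$ be $\log\|u^{n^\alpha}\|^2/\log n$, truncated to $[0,2]$. It is a function of the restriction of $H-E$ to $B_{n^\alpha}$. By Proposition \ref{prop:local}(a) and (b),
\begin{gather}
A(\alpha,E)=A^{\rm in}(\alpha,E)+o(1)\qquad(\alpha>0),\label{eq:inner}\\
0\le A(\beta,E)-A(\alpha,E)\le\beta-\alpha+o(1)\qquad(0\le\alpha<\beta\le1).\label{eq:lip}
\end{gather}
The errors tend to zero in probability, uniformly for $E\in I$, under both $\Prob^0$ and $\Prob_n^0$. We aim to show that $A(\alpha,E)\to\alpha D(E)$.

\subsection{Independence of scales}\label{sec:lln}

\begin{lem}\label{lem:lln}
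For every $E$ and $\alpha$, we have $A(\alpha,E)-d_n(\alpha,E)\to0$ in $L^2(\Prob^0)$.
\end{lem}

\begin{proof}
Let $0<\alpha'<\alpha<\beta\le1$, $r=n^\alpha$ and $Y=A(\beta,E)-A(\alpha,E)$. Let $\mathcal F$ be generated by the sites outside $B_{r/4}$ and the entries of $H$ between them. Take two copies of the model that are conditionally independent given $\mathcal F$. Given their sites, they are principal submatrices of one Gaussian matrix, as in Section \ref{sec:resolvent}; the two sites at the origin count as distinct. Proposition \ref{prop:local}(c), used in both directions, shows that their values $Y,\tilde Y$ satisfy $Y-\tilde Y\to0$ in probability. Therefore
\[
\E^0\big(Y-\E^0[Y\mid\mathcal F]\big)^2=\tfrac12\E(Y-\tilde Y)^2\to0 .
\]

By this and \eqref{eq:inner}, $\Cov^0(A(\alpha',E),Y)$ differs by $o(1)$ from the covariance of $A^{\rm in}(\alpha',E)$ and $\E^0[Y\mid\mathcal F]$. Given $\Xi$, these two variables are independent. Their conditional means are bounded functions of $\Xi\cap B_{n^{\alpha'}}$ and of $\Xi\setminus B_{r/4}$. So the covariance tends to zero by Lemma \ref{lem:sites}(a). In view of \eqref{eq:lip}, Lemma \ref{lem:orth} applies to $x_n(\alpha)=A(\alpha,E)-d_n(\alpha,E)$.
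\end{proof}

\subsection{The growth between two scales}

The function $d_n(\alpha,\cdot)$ could still oscillate rapidly. We must therefore test it against functions that vary on short energy scales.

\begin{lem}\label{lem:mean}
Let $0<\alpha<\beta\le1$ and $\eta=n^{-a}$ with $0<a<\alpha/2$. Let $f_0$ be a real function, possibly depending on $n$, supported in $I$ and with $|f_0|\le2$. Put $f(x)=\frac1\pi\int f_0(E)\im(x-E-i\eta)^{-1}dE$. Then
\[
\int f(E)\big[d_n(\beta,E)-d_n(\alpha,E)-(\beta-\alpha)D(E)\big]\varrho_1(E)\,dE\to0 .
\]
\end{lem}

\begin{proof}
Let $r=n^\alpha$ and $R=n^\beta$.

\emph{Step 1: smoothing the masses.} Let $P_r(t)=(1-e^{-2r/n})/|1-e^{-(r+2\pi it)/n}|^2$ be the Poisson kernel. It is comparable to $(n/r)(1+|t|/r)^{-2}$. Put
\[
\rho_i(t)=\sum_{s\in\Xi}|\psi_i(s)|^2P_r(t-s),\qquad S_i(r)=\frac1n\int_{\T}\rho_i\log\rho_i\,dt .
\]
We claim that, with a deterministic error bound,
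\begin{equation}\label{eq:box}
S_i(r)=\sum_{s\in\Xi}|\psi_i(s)|^2\log\Big(\frac nr\,m_i(s,r)\Big)+O(1).
\end{equation}
Indeed, $|\log\rho_i(t)-\log\rho_i(s)|\le C\log(2+|t-s|/r)$, so $S_i(r)=\sum_s|\psi_i(s)|^2\log\rho_i(s)+O(1)$. Clearly $r\rho_i(s)/n\ge m_i(s,r)/C$. For the other direction, note that $\sum|\psi_i(s)|^2/m_i(s,r)\le1$ when the sum is over an arc of length $r$. Hence $\sum_s|\psi_i(s)|^2\,r\rho_i(s)/(n\,m_i(s,r))\le C$, and Jensen's inequality gives \eqref{eq:box}.

\emph{Step 2: averaging a phase.} This is the Aleksandrov averaging of rank one perturbations; see \cite[Section 10.2]{Simon}. Fix $H$, $i$ and $t$, and let $\omega=e^{-(r+2\pi it)/n}$. Let $U'$ be the compression of $U$ to $\psi_i^\perp$, and define $\mathcal B$ by
\[
\frac1{1-\mathcal B}=\psi_i^*(1-\omega U)^{-1}\psi_i=\frac{\det(1-\omega U')}{\det(1-\omega U)} .
\]
Then $\rho_i(t)=\re\frac{1+\mathcal B}{1-\mathcal B}=\frac{1-|\mathcal B|^2}{|1-\mathcal B|^2}$, and in particular $|\mathcal B|<1$. The measure \eqref{eq:model} is invariant under $U\mapsto(1+(e^{i\theta}-1)\psi_i\psi_i^*)U$, since the factor commutes with $H$. This map fixes $U'$, and by the Schur complement formula it multiplies $\mathcal B$ by $e^{i\theta}$. Write $\langle\cdot\rangle$ for the average over $\theta$. Poisson's formula gives $\langle\rho_i\rangle=1$ and $\langle\rho_i\log|1-\mathcal B|\rangle=\log(1-|\mathcal B|^2)$. Hence
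\[
\langle\rho_i\log\rho_i\rangle=-\langle\rho_i\log|1-\mathcal B|\rangle=\log|\det(1-\omega U')|-\langle\rho_i\log|\det(1-\omega U)|\rangle .
\]
The first term on the right has mean zero in $t$, because $\|U'\|\le1$. Integrate the second in $t$ by Poisson's formula, multiply by $f(\lambda_i)$, and sum over $i$. We obtain
\begin{equation}\label{eq:phase}
\E\sum_if(\lambda_i)S_i(r)=\E\sum_{s,t\in\Xi}f(H)_{ss}\Lambda_r(t-s),\qquad\Lambda_r(t)=-\log|1-e^{-(2r+2\pi it)/n}| .
\end{equation}

\emph{Step 3: reduction to the response to the fugacity.} Put $\Phi=\Lambda_r-\Lambda_R$ and $\Psi=\Phi-\Phi(0)$. Since $\Lambda_r(0)-\Lambda_r(t)=\frac12\log\big(1+\sin^2(\pi t/n)/\sinh^2(r/n)\big)$,
\begin{equation}\label{eq:Phi}
\int_{\T}\Phi=0,\qquad\Phi(0)=\log\frac Rr+O(1),\qquad|\Psi(t)|\le\log\Big(1+\frac{\pi^2|t|^2}{r^2}\Big).
\end{equation}
In particular $\int|\Psi(t)||t|^{-2}dt\le C/r$ and $\|\Psi\|_{L^2(B_\ell)}\le C\ell/\sqrt r$.

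Let $g=\E[f(H)_{00}\mid\Xi]$, and let $g_\ell$ be the same quantity for the restriction of $H$ to $B_\ell$. Then $g=g_1+\sum_\ell(g_{2\ell}-g_\ell)$, with $O(\log n)$ dyadic values of $\ell$. By Proposition \ref{prop:local}(e), $|g_{2\ell}-g_\ell|\le Cn^\epsilon/(\ell\eta)$ when $\Xi\cap B_{2\ell}$ is sparse. Multiplying by the indicator of that event changes the covariance below by a negligible amount. Applying Lemma \ref{lem:sites}(b) to each term gives
\begin{equation}\label{eq:small}
\Big|\Cov^0\Big(g,\sum_{t\in\Xi}\Psi(t)\Big)\Big|\le\frac{Cn^\epsilon\log n}{\eta\sqrt r}+o(1)=o(1)
\end{equation}
for small $\epsilon$, because $a<\alpha/2$.

Next, $K^0(t,t)=K(0)-|K(t)|^2/K(0)$ and $nK(0)=\bar N$. So \eqref{eq:K} and \eqref{eq:Phi} give
\[
\E^0\sum_{t\in\Xi}\Phi(t)=\Phi(0)-\int_{\T}\Phi\,\frac{|K|^2}{K(0)}=\Phi(0)\,(\E^0N-\bar N)+O(1/r).
\]
Combining this with \eqref{eq:small}, we get $\E^0[g\sum_t\Phi(t)]=\Phi(0)\,\E^0[g(N-\bar N)]+o(1)$. Multiply by $\bar N$, and use \eqref{eq:phase} at $r$ and at $R$:
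\begin{equation}\label{eq:sumrule}
\E\sum_if(\lambda_i)\big(S_i(r)-S_i(R)\big)=\Phi(0)\Cov(\Tr f(H),N)+o(n).
\end{equation}

\emph{Step 4: evaluation.} Insert \eqref{eq:box} and \eqref{eq:response} into \eqref{eq:sumrule}. The terms with $\varrho_{n,1}$ cancel, and we find
\[
\E^0\sum_if(\lambda_i)|\psi_i(0)|^2\log\frac{m_i(0,R)}{m_i(0,r)}=\log\frac Rr\int f\varrho_{n,2}+O(1).
\]
The logarithm on the left equals $(A(\beta,\lambda_i)-A(\alpha,\lambda_i))\log n$ unless $|\psi_i(0)|^2<n^{-2}$. Such indices contribute $O(n^{-1}\log n)$. By \eqref{eq:average},
\[
\int f(E)\,\E^0\big[\gamma(\Sigma(E))\,(A(\beta,E)-A(\alpha,E))\big]\,dE=(\beta-\alpha)\int f\varrho_{n,2}+o(1).
\]
Since $\gamma$ is bounded and $|f(E)|\le C/(1+E^2)$, Lemma \ref{lem:lln} allows us to replace $A$ by $d_n$. Also $\E^0\gamma(\Sigma(E))=\varrho_{n,1}(E)$ almost everywhere, by \eqref{eq:average} and \eqref{eq:response}. The lemma follows from \eqref{eq:density} and $\varrho_2=D\varrho_1$.
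\end{proof}

\subsection{Identification of the dimension}

We apply Lemma \ref{lem:orth} in $L^2(I,\varrho_1\,dE)$ to $x_n(\alpha)=d_n(\alpha,\cdot)-\alpha D$. The first hypothesis follows from \eqref{eq:lip} and $0<D<1$. For the second, fix $0<\alpha'<\alpha<\beta\le1$, and take $\eta=n^{-a}$ with $\alpha'/2<a<\alpha/2$.

Replacing $E$ by $E'$ in $A^{\rm in}(\alpha',E)$ amounts to shifting the diagonal entries in $B_{n^{\alpha'}}$ by $E-E'$. For sparse $\Xi$ these are at most $3n^{\alpha'}\log^3n$ independent Gaussians with variance of order one. If $|E-E'|\le\eta\log n$, the shift changes their joint law by $o(1)$ in total variation. By \eqref{eq:inner},
\[
\sup\big\{|d_n(\alpha',E)-d_n(\alpha',E')|:\ E,E'\in I,\ |E-E'|\le\eta\log n\big\}\to0 .
\]
Let $f_0$ equal $x_n(\alpha')$ on $I$ and vanish elsewhere. The last display and the continuity of $D$ show that $\|f-f_0\|_{L^1}\to0$. Lemma \ref{lem:mean} now gives the second hypothesis.

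Hence $\|x_n(\alpha)\|\to0$. Since $\varrho_1$ is bounded below on $I$, Lemma \ref{lem:lln} yields
\begin{equation}\label{eq:limit}
A(\alpha,E)\to\alpha D(E)\qquad(0<\alpha\le1)
\end{equation}
in measure with respect to $\Prob^0\otimes dE$ on $I$.

\subsection{Completion of the proof}\label{sec:end}

For $\alpha<1$, \eqref{eq:inner} shows that \eqref{eq:limit} holds for $A^{\rm in}$. By Lemma \ref{lem:canonical} it remains true for $A^{\rm in}$ under $\Prob^0_n\otimes dE$, and then for $A$ by \eqref{eq:inner} again. By \eqref{eq:lip} it extends to $\alpha=1$.

The chosen eigenvalue $\lambda_i$ is tight. Indeed, $\int x^2\varphi_k^2=2k+1$, and so Proposition \ref{prop:model}(a) gives
\[
\E_n\Tr H^2=\frac1n\big(n+2q\,\partial_q\log Z_n\big)=n+\frac2n\sum_{j=1}^n\frac{jq^j}{1-q^j}\le\Big(1+\frac2c\Big)n .
\]
We may therefore restrict to $\lambda_i\in I$.

Choose $(i,t)$ as in parts (a) and (b), and rotate $t$ to the origin. By \eqref{eq:average}, the joint law of $\lambda_i$, the sites and all entries other than $H_{00}$ is at most $C\,\Prob_n^0\otimes dE$. Thus $A(\alpha,\lambda_i)-\alpha D(\lambda_i)\to0$ in probability. Since
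\[
|\psi_i(0)|^2=\|\xi(\lambda_i)\|^{-2},\qquad m_i(0,r)=\frac{\|\one_r\xi(\lambda_i)\|^2}{\|\xi(\lambda_i)\|^2},
\]
this proves (a) and (b).

For (c), choose an auxiliary site $s$ with probability $|\psi_i(s)|^2$, independently of $t$. The function
\[
V(E)=\frac{|G_{ts}(E)|^2}{\|G(E)e_s\|^2}
\]
does not depend on $H_{ss}$, and its value at $E=\lambda_i$ is $|\psi_i(t)|^2$. By \eqref{eq:average} at the site $s$, it suffices to find the size of $V(E)$ when $s,t\in\Xi$ and $E\in I$ are independent and uniform. For any $\epsilon>0$, sparseness gives $|s-t|\ge n^{1-\epsilon}$ with probability tending to one. Proposition \ref{prop:local}(d) then shows that $V(E)=n^{-2+o(1)}\|G(E)e_t\|^2$. Finally, \eqref{eq:limit} at the site $t$ and Proposition \ref{prop:local}(a) give $\|G(E)e_t\|^2=n^{D(E)+o(1)}$. This proves (c). \qed

\section{Proof of Theorem \ref{thm:lattice}}\label{sec:lattice}

The lattice is sparse and translation invariant. Define $A$ and $d_n$ as before, with $\Prob^0$ the law of $H$. Proposition \ref{prop:local} applies, so \eqref{eq:average}--\eqref{eq:lip} hold. In the proof of Lemma \ref{lem:lln}, the variables $A^{\rm in}(\alpha',E)$ and $\E^0[Y\mid\mathcal F]$ are now exactly independent. Hence $A(\alpha,E)-d_n(\alpha,E)\to0$ in probability for every $E$ and $\alpha$. By \eqref{eq:sigma}, $\E\Tr H^2=O(n)$. The last two paragraphs of Section \ref{sec:end}, with $d_n(\alpha,E)$ in place of $\alpha D(E)$, complete the proof. \qed

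\appendix

\section{The marginals of the MNS model}\label{app}

We prove Proposition \ref{prop:model}. With $X=\sqrt n\,H$, the weight \eqref{eq:model} is
\[
\exp\Big(-\frac{1+q^2}{2(1-q^2)}\Tr X^2+\frac q{1-q^2}\Tr UXU^*X\Big).
\]
Integrate over $U$ by the Harish-Chandra--Itzykson--Zuber formula. The resulting Vandermonde factors cancel the Jacobian of the diagonalization of $X$. So the eigenvalue density is proportional to
\[
\prod_je^{-\frac{1+q^2}{2(1-q^2)}x_j^2}\,\det\big[e^{qx_jx_k/(1-q^2)}\big].
\]
By Mehler's formula this is proportional to $\det[M_H(x_j,x_k)]$, which proves (a).

In the eigenbasis of $U$,
\[
\Tr(H-qUHU^*)^2=\sum_{s,t\in\Xi}|1-qe^{2\pi i(s-t)/n}|^2|H_{st}|^2,
\]
which proves (c). Now integrate out $H$ and use Weyl's formula. The eigenvalues $\omega_j$ of $U$ have density proportional to
\[
\prod_{j<k}\frac{|\omega_j-\omega_k|^2}{|1-q\omega_j\bar\omega_k|^2}.
\]
By Cauchy's determinant formula this is proportional to $\det[(1-q\omega_j\bar\omega_k)^{-1}]$, which proves (b).

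\end{document}
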